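\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\KS{\mathrm{KS}}
\newcommand\ks{\mathrm{ks}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\Pin{\mathrm{Pin}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\sign{\operatorname{sign}}
\newcommand\conn{\mathbin{\sharp}}
\let\eps=\varepsilon

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}

\begin{document}

\title[Isospectral Smooth Structures]{The $t$-invariant and isospectral exotic smooth structures}
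\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J53, 57R55, 58J28}
\keywords{Isospectral manifolds, smooth structure, $t$-invariant, divisor, Kirby-Siebenmann invariant}

\begin{abstract}
We show that the Laplace spectrum of a closed manifold does not determine its smooth structure, even if the manifold is simply connected and its homeomorphism type is given. For each $r\ge1$ we construct $r+1$ simply connected manifolds of dimension $24r+7$ which are isospectral and homeomorphic, but pairwise non-diffeomorphic. They are distinguished by a version of the Crowley-Goette $t$-invariant for divisors of higher codimension.

If fundamental groups are allowed, we obtain such pairs in every dimension $n\ge4$, and these are isospectral on differential forms of all degrees.
\end{abstract}

\maketitle

\section*{Introduction}

In~\cite{CG}, Crowley and Goette attached a number $t_M(E)\in\Q/\Z$ to each quaternionic line bundle $E$ over a closed spin $(4k-1)$-manifold $M$ without rational cohomology in degrees $3$ and~$4$. It is the defect in the index theorem for the Dirac operator twisted by~$E$, and it extends invariants of Kreck and Stolz~\cite{KS}. Two of its features matter here. The relevant index localises on the divisor of~$E$, so the defect is defined as soon as the Euler class of $E$ has a preferred rational trivialisation. Moreover, in dimension~$7$ a homeomorphism can change the defect, and the change is given by the Kirby-Siebenmann invariant.

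We use these ideas to answer a question in inverse spectral geometry. Two closed Riemannian manifolds are called {\em isospectral\/} if their Laplace operators on functions have the same eigenvalues with the same multiplicities. In the language of Kac~\cite{Ka}, the question is whether one can hear a smooth structure: {\em if two isospectral manifolds are homeomorphic, must they be diffeomorphic?}

The first isospectral manifolds that are not isometric were Milnor's flat tori~\cite{Mi}. Vign\'eras~\cite{Vi} and Ikeda~\cite{Ik} found examples that are not homeomorphic, and Sunada~\cite{Su} gave a general construction by finite coverings. Simply connected examples need other methods. Those of Schueth~\cite{Sch} and Gordon~\cite{Go} are families of metrics on one smooth manifold. Sutton~\cite{Sut1} found homogeneous examples, and An, Yu and Yu~\cite{AYY} found simply connected examples of different homotopy types. To our knowledge, all isospectral manifolds that have been shown not to be diffeomorphic already fail to be homeomorphic. The closest result we know is due to Cavenaghi, do~\'O and Speran\c ca~\cite{COS}. They find metrics on certain exotic and standard spheres for which the spectra agree on the functions invariant under a group action. In the opposite direction, $\eta$-invariants of Dirac operators do distinguish many smooth structures~\cite{KS,St,CG}.

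Our main result, proved as Corollary~\ref{cor:main}, is that the answer is negative even for simply connected manifolds.

\begin{Theorem}\label{thm:A}
For every $r\ge1$ there are $r+1$ closed simply connected Riemannian manifolds of dimension $24r+7$ such that
\begin{enumerate}
\item any two of them are isospectral,
\item any two of them are homeomorphic,
\item no two of them are diffeomorphic, or even piecewise linearly (PL) homeomorphic.
\end{enumerate}
\end{Theorem}

The homeomorphisms preserve stable tangent bundles, see Remark~\ref{rem:tangent}, so we need a secondary invariant to tell the manifolds apart. They are total spaces of bundles over a $7$-manifold~$N$, with a torus as structure group. Inverting one circle factor of this torus does not change the spectrum. We arrange that the inversion can be undone by a homeomorphism of~$N$, but only by one that changes the $t$-invariant of~$N$. The main work is to show that the smooth total space remembers both the bundle and the $t$-invariant of its base.

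If we allow fundamental groups, then we can reach every dimension in which exotic smooth structures exist. The following is Theorem~\ref{thm:four} together with Corollary~\ref{cor:all}.

\begin{Theorem}\label{thm:B}
For every $n\ge4$ there are two closed connected Riemannian $n$-manifolds which are homeomorphic but not diffeomorphic, and whose Hodge Laplacians on $p$-forms have the same spectrum for every~$p$.
\end{Theorem}

The manifolds in Theorem~\ref{thm:B} are not orientable, and in Theorem~\ref{thm:A} we only compare the spectra on functions. We do not decide whether an exotic sphere can be isospectral to the standard sphere with some metric.

Section~\ref{sec:t} extends the $t$-invariant to divisors of higher codimension and computes its change under homeomorphisms. Section~\ref{sec:sc} contains the isospectral construction and the proof of Theorem~\ref{thm:A}. In Section~\ref{sec:four} we prove Theorem~\ref{thm:B}, using Sunada's method and an average of twisted $\eta$-invariants.

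\section{Secondary invariants of divisors}\label{sec:t}

In~\ref{sub:def} we replace the quaternionic line bundle over a $7$-manifold by a spin vector bundle of rank $n-3$ over an $n$-manifold, and we define the corresponding defect. In~\ref{sub:homeo} we study its behaviour under homeomorphisms, and in~\ref{sub:seven} we describe the $7$-manifolds that will serve as base spaces.

Manifolds are smooth unless we call them topological. Cohomology has integer coefficients unless others are shown, but Pontrjagin classes are rational. We write $L(x)$ for the complex line bundle with first Chern class~$x$.

\subsection{The \texorpdfstring{$t$}{t}-invariant in higher codimension}\label{sub:def}

Let $\delta=(u;\xi_1,c_1,\dots,\xi_m,c_m)$ be a tuple of cohomology classes of degree~$2$ on some space. We put
\begin{equation}\label{eq:V}
 w=\sum_{j=1}^m(\xi_j-c_j)\;,\qquad
 V_\delta=L(u)\oplus L(w-u)\oplus\bigoplus_{j=1}^mL(\xi_j+c_j)\;.
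\end{equation}
The first Chern class of $V_\delta$ is $2\sum_j\xi_j$, so $V_\delta$ is a spin bundle of real rank $2m+4$. Its Euler class can be written in terms of
\[ q_0=u^2\qquad\text{and}\qquad q_j=\xi_j^2-c_j^2\quad(1\le j\le m) \]
as
\begin{equation}\label{eq:e}
 e(V_\delta)=-q_0\prod_{j=1}^m(\xi_j+c_j)
   +\sum_{i=1}^mq_i\,u\prod_{j\ne i}(\xi_j+c_j)\;.
\end{equation}

Now let $M$ be a closed simply connected spin manifold of dimension $2m+7$ with $H^3(M;\Q)=0$. We call a tuple $\delta$ on $M$ a {\em divisor datum\/} if
\begin{enumerate}
\item the classes $q_0,\dots,q_m$ vanish in $H^4(M;\Q)$, and
\item $M$ bounds a compact spin manifold $W$ over which all classes in $\delta$ extend.
\end{enumerate}
Choose $W$ and the extensions, and keep the same letters for the extended classes. Each $q_i$ has a lift $\bar q_i\in H^4(W,M;\Q)$, which is unique because $H^3(M;\Q)=0$. Substituting $\bar q_i$ for $q_i$ in~\eqref{eq:e} gives a lift $\bar e\in H^{2m+4}(W,M;\Q)$ of the Euler class.

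\begin{Definition}\label{def:t}
The {\em $t$-invariant\/} of a divisor datum $\delta$ on $M$ is
\[ t_M(\delta)=\frac1{48}\,\Bigl(\bar e\smile\bigl(p_1(W)-p_1(V_\delta)\bigr)\Bigr)[W,M]\quad\in\quad\Q/\Z\;. \]
\end{Definition}

Theorem~\ref{thm:homeo} below shows that this does not depend on the choices. The order of the pairs $(\xi_j,c_j)$ plays no role, and reversing the orientation of $M$ changes the sign.

\begin{Remark}
For $m=0$ we write $t_M(u)$. Then $V_\delta=L(u)\oplus L(-u)$ is a quaternionic line bundle, and $t_M(u)$ is its $t$-invariant in the sense of Crowley and Goette. It is also the invariant $s_2$ of~\cite{KS}, see \cite[\S2.3]{CG}. For $m>0$ the group $H^4(M;\Q)$ and the class $p_1(M)$ may be non-zero. As in \cite[\S\S1.2, 1.3]{CG}, only the Euler class has to be trivialised.
\end{Remark}

\subsection{Exotic homeomorphisms}\label{sub:homeo}

A homeomorphism $h\colon M'\to M$ of closed manifolds of dimension at least~$5$ has a Kirby-Siebenmann invariant $\KS(h)\in H^3(M;\Z/2)$. It vanishes if $h$ is a PL homeomorphism, and every class occurs as $\KS(h)$ for some PL manifold~$M'$, see~\cite{KiSi}. The next theorem extends the formula of \cite[\S2.2]{CG}, which concerns $2$-connected $7$-manifolds.

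\begin{Theorem}\label{thm:homeo}
Let $h\colon M'\to M$ be an orientation preserving homeomorphism between manifolds as in~\ref{sub:def}. Suppose that $\delta$ and $h^*\delta$ are divisor data. Then, for any choice of coboundaries and extensions,
\[ t_{M'}(h^*\delta)-t_M(\delta)=\frac12\,\bigl(\KS(h)\smile e(V_\delta)\bigr)[M]\quad\in\quad\tfrac12\Z/\Z\;. \]
In particular, $t_M(\delta)$ is well defined, and it is invariant under orientation preserving PL homeomorphisms.
\end{Theorem}

\begin{proof}
Let $W$ and $W'$ be the coboundaries, and form the closed oriented topological manifold $U=W'\cup_h(-W)$. By the Mayer-Vietoris sequence the extended tuples glue to a tuple on~$U$, which defines a bundle $V\to U$ by~\eqref{eq:V}. Since $H^1(M;\Z/2)=0$, we also have $w_2(U)=0$.

Because $H^3(M;\Q)=0$, a class in $H^4(U;\Q)$ is determined by its restrictions to $W$ and~$W'$. Hence the class $q_i$ on $U$ is the sum of the images of its two relative lifts. Now~\eqref{eq:e} gives
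\begin{equation}\label{eq:glue}
 t_{M'}(h^*\delta)-t_M(\delta)=\frac1{48}\,\Bigl(e(V)\smile\bigl(p_1(U)-p_1(V)\bigr)\Bigr)[U]\;.
\end{equation}

By topological transversality \cite[\S9.5]{FQ}, the bundle $V$ has a section whose zero set is a closed topological $4$-manifold $Y$ with normal bundle~$V|_Y$. This divisor is Poincar\'e dual to~$e(V)$, and it is spin because $U$ and $V$ are. The right hand side of~\eqref{eq:glue} is
\[ \frac1{48}\,p_1(Y)[Y]=\frac1{16}\sign(Y)\;. \]
The topological form of Rokhlin's theorem \cite[\S10.2]{FQ} says that $\sign(Y)/8$ is congruent modulo~$2$ to $\ks(Y)[Y]$, where $\ks$ denotes the Kirby-Siebenmann class in $H^4(\,\cdot\,;\Z/2)$.

Since $V$ is a vector bundle, $\ks(Y)$ is the restriction of~$\ks(U)$. The obstruction to extending the PL structures of $W$ and $W'$ across a collar of $M$ is~$\KS(h)$. So $\ks(U)$ is the image of $\KS(h)$ under the Mayer-Vietoris coboundary, and
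\[ \ks(Y)[Y]=\bigl(\ks(U)\smile e(V)\bigr)[U]=\bigl(\KS(h)\smile e(V_\delta)\bigr)[M]\;. \]
This proves the formula. Independence of the choices is the case where $h$ is the identity.
\end{proof}

\subsection{Examples in dimension \texorpdfstring{$7$}{7}}\label{sub:seven}

We first give two homeomorphic manifolds whose $t$-invariants differ, even up to sign.

\begin{Example}\label{ex:Q}
Let $u$ be the standard generator of $H^2(\C P^2)$, let $W$ be the disc bundle of $L(u)\oplus L(2u)$ over~$\C P^2$, and let $Q=\partial W$. Then $W$ is spin with $p_1(W)=8u^2$. The manifold $Q$ is simply connected, and the Gysin sequence gives
\[ H^2(Q)=\Z\,u\;,\qquad H^3(Q)=0\;,\qquad H^4(Q)=(\Z/2)\,u^2\;. \]
The relative lift of $u^2$ is half the Thom class, so
\[ t_Q(u)=-\frac1{48}\cdot\frac12\cdot(8-2)=-\frac1{16}\;. \]

By Poincar\'e duality there is a class $\kappa\in H^3(Q;\Z/2)$ with $\kappa\smile u^2\ne0$. Every PL $7$-manifold is smoothable, so there are a smooth manifold $Q'$ and a homeomorphism $g\colon Q'\to Q$ with $\KS(g)=\kappa$. We orient $Q'$ by means of~$g$. The class $g^*u$ is a divisor datum because $\Omega_7^{\Spin}(\C P^\infty)=0$, see~\cite{KS}. Theorem~\ref{thm:homeo} gives $t_{Q'}(g^*u)=\frac7{16}$.
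\end{Example}

For $r\ge1$, let $N_r$ be the connected sum of $r$ copies of $Q'$ and $r$ copies of~$Q$. The generators of the summands form a basis $u_1,\dots,u_r,v_1,\dots,v_r$ of $H^2(N_r)$, where the $u_j$ come from the copies of~$Q'$.

\begin{Proposition}\label{prop:N}
The simply connected spin manifold $N=N_r$ has the following properties.
\begin{enumerate}
\item\label{N1} $H^2(N)$ has rank at least~$2$, $H^3(N)=0$, and $H^4(N)$ is a finite $2$-group.
\item\label{N2} $N$ bounds a compact spin manifold $W$ such that $H^2(W)\to H^2(N)$ is onto.
\item\label{N3} $t_N(u_j)=\frac7{16}$ and $t_N(v_j)=-\frac1{16}$ for all~$j$.
\item\label{N4} For each $j$, some homeomorphism of $N$ exchanges $u_j$ and $v_j$ and fixes the other basis elements.
\end{enumerate}
\end{Proposition}

\begin{proof}
Part~\eqref{N1} is clear. For~\eqref{N2} and~\eqref{N3}, take the boundary connected sum of coboundaries of the summands, and extend each basis element by zero over the other coboundaries. For~\eqref{N4}, use $g$ to identify $N$ topologically with the connected sum of $2r$ copies of~$Q$, and exchange two of these copies.
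\end{proof}

\section{Simply connected isospectral manifolds}\label{sec:sc}

This section contains the proof of Theorem~\ref{thm:A}. The only analytic input is Lemma~\ref{lem:spec}. In~\ref{sub:M} we construct the manifolds and state Theorem~\ref{thm:M}, which compares their spectra, homeomorphism types and smooth structures. Its proof occupies~\ref{sub:rigid} and~\ref{sub:comp}.

\subsection{Reversing circle actions}

Let $N$ and $F$ be closed Riemannian manifolds, and let the circle act isometrically on~$F$. Let $A_1,\dots,A_s$ be Hermitian line bundles over $N$ with unitary connections. The fibre product $P$ of their unit circle bundles is a principal $T^s$-bundle with connection. Let the $i$-th circle act on the $i$-th factor of~$F^s$, and consider
\[ M=P\times_{T^s}F^s\longrightarrow N\;. \]
We give $M$ the metric in which the fibres carry the product metric of~$F^s$, and the horizontal spaces are orthogonal to the fibres and project isometrically to~$N$.

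\begin{Lemma}\label{lem:spec}
The spectrum of $M$ does not change if one of the bundles $A_i$ is replaced by its dual, with the dual connection.
\end{Lemma}

\begin{proof}
Choose an orthonormal basis $(\varphi_\alpha)_{\alpha\in I}$ of $L^2(F;\C)$ with
\[ \Delta\varphi_\alpha=\lambda_\alpha\varphi_\alpha\qquad\text{and}\qquad
 \varphi_\alpha(\zeta y)=\zeta^{-k_\alpha}\varphi_\alpha(y)\quad\text{for }\zeta\in S^1\;. \]
Lift a smooth function $f$ on $M$ to $P\times F^s$ and expand it as
\[ f(p,y_1,\dots,y_s)=\sum_{\alpha\in I^s}f_\alpha(p)\,\varphi_{\alpha_1}(y_1)\cdots\varphi_{\alpha_s}(y_s)\;. \]
Then $f_\alpha$ is a section of $A^\alpha=\bigotimes_iA_i^{k_{\alpha_i}}$. In a local trivialisation the volume measure of $M$ is the product measure. Splitting $df$ into its horizontal and vertical parts, we obtain
\[ \|f\|^2=\sum_\alpha\|f_\alpha\|^2\;,\qquad
 \|df\|^2=\sum_\alpha\Bigl(\|\nabla f_\alpha\|^2+(\lambda_{\alpha_1}+\dots+\lambda_{\alpha_s})\,\|f_\alpha\|^2\Bigr)\;. \]
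So the Laplacian of $M$ is unitarily equivalent to the direct sum of the operators $\nabla^*\nabla+\lambda_{\alpha_1}+\dots+\lambda_{\alpha_s}$ on the bundles $A^\alpha$, for $\alpha\in I^s$.

Complex conjugation of functions on $F$ preserves eigenvalues and negates weights. Hence there is a bijection of $I$ which preserves $\lambda_\alpha$ and negates~$k_\alpha$. Applying it to the $i$-th index alone matches the summands for $A_i$ with those for its dual.
\end{proof}

\begin{Remark}
The separation of variables is that of B\'erard-Bergery and Bourguignon~\cite{BB}. Comparing spectra one representation at a time is the principle behind~\cite{Sch,Go,Sut2}. The point of Lemma~\ref{lem:spec} is that conjugation of functions need not come from a diffeomorphism of $F$ which reverses the action. If such a diffeomorphism exists, the two total spaces are diffeomorphic. We must therefore choose $F$ with some care.
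\end{Remark}

\subsection{Bundles over \texorpdfstring{$7$}{7}-manifolds}\label{sub:M}

We start with a $10$-manifold whose orientation is determined by its cohomology and the Steenrod power $\mathcal P^1$ at the prime~$3$. For this use of Steenrod powers, compare M\"ullner~\cite{Mu}.

\begin{Lemma}\label{lem:X}
There is a closed oriented $2$-connected rational homology $10$-sphere $X$ such that $H^3(X;\Z/3)\cong\Z/3$ and $(\sigma\smile\mathcal P^1\sigma)[X]=1$ for a generator~$\sigma$.
\end{Lemma}

\begin{proof}
By~\cite{BS}, $H^*(\Sp(2);\Z/3)$ is the exterior algebra on a class $\sigma$ of degree~$3$ and on~$\mathcal P^1\sigma$. Represent three times a generator of $\pi_3(\Sp(2))\cong\Z$ by an embedded sphere. Its normal bundle is trivial, and we let $X$ be the result of surgery on it. The trace of the surgery is homotopy equivalent both to $\Sp(2)\cup e^4$ and to $X\cup e^7$. Therefore $X$ is $2$-connected, with $H_3(X)\cong\Z/3$ and $H_4(X)=H_5(X)=0$. By duality $X$ is a rational homology sphere.

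The class $\sigma$ extends over the trace and restricts to a generator on~$X$. By bordism invariance, $\sigma\smile\mathcal P^1\sigma$ is non-zero on~$X$. We choose the orientation for which its value is~$1$.
\end{proof}

Put
\[ Z=(S^2)^5\conn X\;. \]
This manifold is simply connected and spin, with $p_1(Z)=0$. It has the rational cohomology ring of $(S^2)^5$, and $H^2(Z)$ has the standard basis $x_1,\dots,x_5$. By Lemma~\ref{lem:X},
\begin{equation}\label{eq:chiral}
 x_1x_2x_3x_4x_5=\sigma\smile\mathcal P^1\sigma\quad\in\quad H^{10}(Z;\Z/3)\;.
\end{equation}
Let $z=x_1+\dots+x_5$, and let $F$ be the total space of the $\C P^1$-bundle $\mathbb P(L(2z)\oplus\C)$ over~$Z$. The circle acts on $F$ by scalar multiplication on~$L(2z)$. We fix an invariant metric on~$F$.

For the rest of this section, $N$ is a closed simply connected spin $7$-manifold with properties \eqref{N1} and~\eqref{N2} of Proposition~\ref{prop:N}. Given a tuple $a=(a_1,\dots,a_s)$ of non-zero classes in $H^2(N)$, we take $A_i=L(2a_i)$ and define
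\[ M(a)=P\times_{T^s}F^s\;. \]
This is a closed simply connected manifold of dimension $12s+7$.

\begin{Theorem}\label{thm:M}
Let $a$ and $a'$ be $s$-tuples of non-zero classes in $H^2(N)$.
\begin{enumerate}
\item\label{M1} The $2^s$ manifolds $M(\pm a_1,\dots,\pm a_s)$ carry metrics which all have the same spectrum.
\item\label{M2} If $a=h^*a'$ for a homeomorphism $h$ of~$N$, then $M(a)$ and $M(a')$ are homeomorphic.
\item\label{M3} If $M(a)$ and $M(a')$ are PL homeomorphic, then there are an automorphism $\phi$ of $H^2(N)$ and a permutation $\pi$ such that
\[ \phi(a_i')=a_{\pi(i)}\quad\text{for all }i\;,\qquad
 t_N(\phi(u))=\pm t_N(u)\quad\text{for all }u\in H^2(N)\;. \]
\end{enumerate}
\end{Theorem}

We postpone the proof and first deduce Theorem~\ref{thm:A}. Take $N=N_r$ and $s=2r$. For $0\le k\le r$, let $a^{(k)}$ consist of the $r$ pairs
\[ (u_j+v_j,\;u_j-v_j)\quad\text{for }j\le k\;,\qquad
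   (u_j+v_j,\;v_j-u_j)\quad\text{for }j>k\;. \]

\begin{Corollary}\label{cor:main}
The manifolds $M(a^{(0)}),\dots,M(a^{(r)})$ are homeomorphic and carry isospectral metrics, but no two of them are PL homeomorphic.
\end{Corollary}

\begin{proof}
The tuples differ only in signs, and they are related by the homeomorphisms of Proposition~\ref{prop:N}~\eqref{N4}. So parts \eqref{M1} and~\eqref{M2} of Theorem~\ref{thm:M} apply.

Two different entries of $a^{(k)}$ are congruent modulo~$2$ exactly when they belong to the same pair. The half-sums of the pairs are
\[ u_1,\dots,u_k,\;v_{k+1},\dots,v_r\;. \]
If $M(a^{(k)})$ and $M(a^{(l)})$ are PL homeomorphic, then the automorphism $\phi$ of Theorem~\ref{thm:M}~\eqref{M3} maps the half-sums for $l$ bijectively to those for~$k$. By Proposition~\ref{prop:N}~\eqref{N3}, exactly $l$ of the former and exactly $k$ of the latter have $t$-invariant~$\pm\frac7{16}$. Hence $k=l$.
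\end{proof}

\subsection{The effect of homeomorphisms on cohomology}\label{sub:rigid}

Write $x_{i1},\dots,x_{i5}$, $z_i$ and $\sigma_i$ for the classes coming from the $i$-th factor of~$Z^s$, and put
\[ \omega_i=x_{i1}\cdots x_{i5}\;,\qquad c_i=a_i+z_i\;. \]
Then $M(a)$ is the fibre product of the bundles $\mathbb P(L(2c_i)\oplus\C)$ over $N\times Z^s$. The $i$-th of these has two disjoint sections, at zero and at infinity. Their dual classes differ by~$2c_i$, so we can write them as $\xi_i+c_i$ and $\xi_i-c_i$. By the Leray-Hirsch theorem,
\begin{equation}\label{eq:ring}
 H^*(M(a))=H^*(N\times Z^s)[\xi_1,\dots,\xi_s]\big/(\xi_1^2-c_1^2,\dots,\xi_s^2-c_s^2)\;,
\end{equation}
and the same holds with coefficients in $\Q$ or~$\Z/3$. In particular, $H^3(M(a);\Q)=0$, and $\sigma_1,\dots,\sigma_s$ form a basis of $H^3(M(a);\Z/3)$.

The tangent bundle of $M(a)$ is stably isomorphic to the pullback of
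\begin{equation}\label{eq:tangent}
 TN\oplus T(Z^s)\oplus\bigoplus_iL(2c_i)\;.
\end{equation}
So $M(a)$ is spin. Since $H^4(N;\Q)=0$, we have
\begin{equation}\label{eq:p1}
 p_1(M(a))=4\sum_ic_i^2=4\sum_iz_i^2+8\sum_ia_iz_i\;.
\end{equation}
We denote the corresponding classes on $M(a')$ by $c_i'$ and~$\xi_i'$.

\begin{Proposition}\label{prop:rigid}
Let $f\colon M(a)\to M(a')$ be a homeomorphism. Then $f^*$ restricts to an automorphism of~$H^2(N)$. There is a permutation $\pi$ such that $f^*$ maps the set $\{x_{i1},\dots,x_{i5}\}$ onto $\{x_{\pi(i)1},\dots,x_{\pi(i)5}\}$, and
\[ f^*a_i'=a_{\pi(i)}\;,\qquad f^*c_i'=c_{\pi(i)}\;,\qquad f^*\xi_i'=\pm\xi_{\pi(i)}\;. \]
\end{Proposition}

\begin{proof}
We first determine the rational classes of degree~$2$ with square zero. Let $y=d+\sum_i\alpha_i\xi_i$ with $d\in H^2(N\times Z^s;\Q)$. Then
\[ y^2=d^2+\sum_i\alpha_i^2c_i^2+2\sum_i\alpha_i\,d\,\xi_i+2\sum_{i<j}\alpha_i\alpha_j\,\xi_i\xi_j\;. \]
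Together with~\eqref{eq:ring}, this shows:
\begin{equation}\label{eq:square}
 \text{if }y^2\in H^4(N\times Z^s;\Q)\;,\text{ then }y=d\text{ or }y=\alpha_i\xi_i\text{ for some }i\;.
\end{equation}
The classes $c_i^2=z_i^2+2a_iz_i$ are linearly independent, so $y^2=0$ implies $y=d$. By the K\"unneth theorem, $d^2=0$ exactly when $d$ lies in $H^2(N;\Q)$ or on one of the lines~$\Q x_{ik}$. The first of these subspaces has dimension at least~$2$. Hence $f^*$ preserves $H^2(N)$ and, being an integral isomorphism, permutes the $x_{ik}$ up to sign.

Next we work modulo~$3$. Fix $i$ and write $f^*\sigma_i=\sum_j\beta_j\sigma_j$. By~\eqref{eq:chiral},
\[ f^*\omega_i=\sum_j\beta_j^2\,\omega_j+\sum_{j\ne l}\beta_j\beta_l\;\sigma_j\smile\mathcal P^1\sigma_l\;. \]
Up to sign, the left hand side is a product of five distinct classes~$x_{jk}$. By the K\"unneth theorem, these products and the classes $\sigma_j\smile\mathcal P^1\sigma_l$ with $j\ne l$ are linearly independent. So exactly one $\beta_j$ is non-zero, and we call its index~$\pi(i)$. Then $\beta_{\pi(i)}^2=1$ and $f^*\omega_i=\omega_{\pi(i)}$. Thus $\pi$ is a permutation, and $f^*$ maps $x_{i1},\dots,x_{i5}$, in some order, to classes
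\begin{equation}\label{eq:signs}
 \eps_{i1}x_{\pi(i)1},\;\dots,\;\eps_{i5}x_{\pi(i)5}\qquad\text{with}\qquad\eps_{ik}=\pm1\;,\quad\prod_{k=1}^5\eps_{ik}=1\;.
\end{equation}

By Novikov's theorem~\cite{No}, $f^*$ preserves the rational class~$p_1$. We compare the terms of~\eqref{eq:p1} in $H^2(N;\Q)\cdot x_{\pi(i)k}$ and find
\[ \eps_{ik}\,f^*a_i'=a_{\pi(i)}\qquad\text{for }k=1,\dots,5\;. \]
As $a_{\pi(i)}\ne0$, the five signs agree. By~\eqref{eq:signs} they are all equal to~$1$. This gives $f^*a_i'=a_{\pi(i)}$ and $f^*c_i'=c_{\pi(i)}$.

Finally, $f^*$ preserves $H^2(N\times Z^s)$, so $f^*\xi_i'$ is not in this group. Its square is~$c_{\pi(i)}^2$. Now~\eqref{eq:square} and the independence of the $c_j^2$ give $f^*\xi_i'=\pm\xi_{\pi(i)}$.
\end{proof}

\subsection{Computation of the \texorpdfstring{$t$}{t}-invariant}\label{sub:comp}

We apply Section~\ref{sec:t} with $m=6s$. For $u\in H^2(N)$ and $\eps\in\{\pm1\}^s$, let $\delta_a(u,\eps)$ be the tuple on $M(a)$ which consists of the class~$u$, the $5s$ pairs $(x_{ik},0)$ and the $s$ pairs $(\eps_i\xi_i,c_i)$.

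\begin{Proposition}\label{prop:comp}
The tuple $\delta=\delta_a(u,\eps)$ is a divisor datum, and
\[ t_{M(a)}(\delta)=\pm t_N(u)\;. \]
\end{Proposition}

\begin{proof}
Extend $u$ and the $a_i$ over a spin manifold $W$ with boundary~$N$. Let $\widehat W$ be the fibre product of the bundles $\mathbb P(L(2c_i)\oplus\C)$ over $W\times Z^s$. Formulas \eqref{eq:ring} and~\eqref{eq:tangent} hold for~$\widehat W$, with $W$ in place of~$N$. So $\widehat W$ is a spin manifold with boundary~$M(a)$, and $\delta$ extends over it. The class $q_0=u^2$ is rationally zero on~$M(a)$, and $q_1,\dots,q_m$ vanish on all of~$\widehat W$. Hence $\delta$ is a divisor datum.

By uniqueness of the lifts, $\bar q_1=\dots=\bar q_m=0$, and $\bar q_0$ is pulled back from $H^4(W,N;\Q)$. Therefore
\[ \bar e=-\bar q_0\smile\prod_{i=1}^s\omega_i\,(\eps_i\xi_i+c_i)\;. \]
Choose a point of~$Z^s$. In the $i$-th projective bundle choose the section at zero if $\eps_i=1$, and the section at infinity if $\eps_i=-1$. This defines a section $S\cong W$ of $\widehat W\to W$, and up to sign the product above is Poincar\'e dual to~$S$.

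On $S$ we have $x_{ik}=0$ and $\eps_i\xi_i=c_i=a_i$. In particular the class $w$ of~\eqref{eq:V} vanishes on~$S$, and
\[ p_1(V_\delta)|_S=2u^2+4\sum_ia_i^2\;,\qquad p_1(\widehat W)|_S=p_1(W)+4\sum_ia_i^2\;. \]
We conclude that
\[ t_{M(a)}(\delta)=\pm\frac1{48}\,\Bigl(-\bar q_0\smile\bigl(p_1(W)-2u^2\bigr)\Bigr)[W,N]=\pm t_N(u)\;.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:M}]
Part~\eqref{M1} is Lemma~\ref{lem:spec}, for any metric on $N$ and any connections on the~$A_i$. In~\eqref{M2} we have $L(2a_i)\cong h^*L(2a_i')$, so the topological bundle $M(a)\to N$ is the pullback of $M(a')\to N$ along~$h$.

For~\eqref{M3}, let $f\colon M(a)\to M(a')$ be a PL homeomorphism. Let $\phi$ be the restriction of $f^*$ to $H^2(N)$, and let $\pi$ be as in Proposition~\ref{prop:rigid}. That proposition gives $\phi(a_i')=a_{\pi(i)}$. It also shows that $f^*$ maps $\delta'=\delta_{a'}(u,(1,\dots,1))$ to $\delta_a(\phi(u),\eps)$ for some~$\eps$, up to the order of the pairs. By Proposition~\ref{prop:comp} and Theorem~\ref{thm:homeo},
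\[ t_N(\phi(u))=\pm t_{M(a)}(f^*\delta')=\pm t_{M(a')}(\delta')=\pm t_N(u)\;.\qedhere \]
\end{proof}

\begin{Remark}\label{rem:tangent}
The only obstruction to a stable framing of a spin $7$-manifold is its integral spin characteristic class in degree~$4$. Its reduction modulo~$2$ is the fourth Wu class, which vanishes in dimension~$7$. Since $H^4(N_r)$ has exponent~$2$, the manifold $N_r$ is stably parallelisable. By~\eqref{eq:tangent}, the homeomorphisms in Corollary~\ref{cor:main} therefore preserve stable tangent bundles.
\end{Remark}

\section{Isospectral coverings of \texorpdfstring{$4$}{4}-manifolds}\label{sec:four}

We now prove Theorem~\ref{thm:B}. The invariant is the $\Pin^+$-bordism class, which detects the exotic $4$-manifolds of Kreck~\cite{Kr1} and which Stolz~\cite{St} identified as an $\eta$-invariant. Our two manifolds will cover a common $\Pin^+$-manifold, and the induced structures will be bordant. In the spirit of~\cite{CG}, we therefore consider the twists of the invariant by all line bundles, this time real ones.

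We use the following facts from~\cite{KT}. A manifold has a $\Pin^+$-structure if and only if $w_2=0$, and then $H^1(\,\cdot\,;\Z/2)$ acts freely and transitively on the set of these structures. Acting by $w_1$ negates the bordism class. The group $\Omega_4^{\Pin^+}$ is cyclic of order~$16$ with generator~$\R P^4$, and in topological $\Pin^+$-bordism $\R P^4$ has order~$8$.

For a closed $4$-manifold $Y$ with $w_2(Y)=0$, let $\gamma(Y)$ be the average of
\[ \exp\bigl(2\pi i\,[Y,\mathfrak s]/16\bigr) \]
over all $\Pin^+$-structures $\mathfrak s$ on~$Y$, where $[Y,\mathfrak s]\in\Z/16$ is the bordism class. This is a diffeomorphism invariant. It is multiplicative under connected sum, and it equals~$1$ for $S^1\times S^3$ and for $S^2\times S^2$.

Start with the constant map $\R P^4\to T^2$. Two surgeries on $0$-spheres add free generators to the fundamental group, and we map these to a basis of~$\pi_1(T^2)$. Three surgeries on circles then kill the commutators of the generators. With suitable framings, all five are $\Pin^+$-surgeries over~$T^2$. The result is a $\Pin^+$-manifold $R\to T^2$, bordant to $\R P^4$ over~$T^2$, with
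\[ \pi_1(R)=\Z/2\times\Z^2\;. \]
The two projections are given by $w_1$ and by the map to~$T^2$. We write $R_d$ for the pullback to $R$ of any connected $d$-fold covering $T^2\to T^2$.

\begin{Lemma}\label{lem:R}
We have $\gamma(R_d)=\cos(\pi d/8)$. If $d\equiv\pm d'$ modulo~$8$, then $R_d$ and $R_{d'}$ become homeomorphic after connected sum with suitable numbers of copies of $S^2\times S^2$.
\end{Lemma}

\begin{proof}
The trace of the surgeries lifts to a $\Pin^+$-bordism over $T^2$ from $R_d$ to $d$ copies of~$\R P^4$, each mapped to a point. We can twist the structure on this bordism by any class from $H^1(T^2;\Z/2)$ without changing it on the copies of~$\R P^4$. So four of the eight structures on $R_d$ have bordism class~$d$. The other four arise by acting with~$w_1$, and they have class~$-d$. This gives the value of~$\gamma$.

The $\Pin^+$-structure and the map to the torus define a $2$-connected map $R_d\to B\Pin^+\times T^2$, that is, a normal $1$-smoothing. If $d\equiv\pm d'$ modulo~$8$, then $R_d$ and $R_{d'}$ have normal $1$-smoothings which are topologically bordant. Kreck's stable classification theorem says that closed $4$-manifolds with this property are stably homeomorphic; see \cite[Theorem~C]{Kr2}, and~\cite{HKT} for the topological category.
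\end{proof}

\begin{Theorem}\label{thm:four}
There is a closed $4$-manifold $B$ with connected finite coverings $Y$ and $Y'$ such that
\begin{enumerate}
\item\label{F1} the two coverings define isomorphic real permutation representations of~$\pi_1(B)$,
\item\label{F2} $Y$ and $Y'$ are homeomorphic, and their fundamental groups have trivial centre,
\item\label{F3} $\gamma(Y)=-\gamma(Y')\ne0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
For a prime~$p$, the group $G_p=\mathrm{GL}_3(\Z/p)$ acts transitively on the set $\Pi_p$ of points and on the set $\Pi_p^*$ of lines of the projective plane over~$\Z/p$. The two actions have the same permutation character, because every matrix is conjugate to its transpose. Let $H_p\cong(\Z/p)^2$ be the group of translations of an affine plane. On $\Pi_p$ it has one orbit of size $p^2$ and $p+1$ fixed points. On $\Pi_p^*$ it has $p+1$ orbits of size $p$ and one fixed point.

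The group $G=G_3\times G_5$ acts transitively on
\[ \Omega=\Pi_3\times\Pi_5^*\qquad\text{and}\qquad\Omega'=\Pi_3^*\times\Pi_5\;. \]
These sets have $13\cdot31=403$ elements and the same permutation character. Let $g$ be the size of a generating set of~$G$. For $l\ge0$, put
\[ B=101\,R\;\conn\;g\,(S^1\times S^3)\;\conn\;l\,(S^2\times S^2)\;, \]
where multiples denote connected sums. We define a surjection $\pi_1(B)\to G$ on the free factors. The fundamental groups of $39$ copies of $R$ map through $\Z^2$ onto~$H_3$, and those of the other $62$ copies map through $\Z^2$ onto~$H_5$. The remaining $g$ generators map to the generators of~$G$. Let $Y$ and $Y'$ be the coverings with fibres $\Omega$ and~$\Omega'$. They are connected and satisfy~\eqref{F1}.

Each covering is a connected sum of coverings of the summands of~$B$, one for each orbit, and of some $S^3$-bundles over~$S^1$. As the $R_d$ are not orientable, we may take these bundles to be trivial. We have $39\cdot31=3\cdot403$ and $62\cdot13=2\cdot403$. So the orbits listed above give
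\begin{align*}
 Y&\cong403\,\bigl(3\,(R_9\conn4R_1)\conn2\,(6R_5\conn R_1)\bigr)\conn\;b\,(S^1\times S^3)\;\conn\;403\,l\,(S^2\times S^2)\;,\\
 Y'&\cong403\,\bigl(3\,(4R_3\conn R_1)\conn2\,(R_{25}\conn6R_1)\bigr)\conn\;b'\,(S^1\times S^3)\;\conn\;403\,l\,(S^2\times S^2)\;.
\end{align*}
The expressions in the large brackets are
\[ 14\,R_1\conn3\,R_9\conn12\,R_5\qquad\text{and}\qquad15\,R_1\conn2\,R_{25}\conn12\,R_3\;. \]
Each has $17$ summands with $d\equiv1$ and $12$ summands with $d\equiv\pm3$ modulo~$8$. By~\eqref{F1}, the first Betti numbers of $Y$ and $Y'$ agree, so $b=b'$.

By Lemma~\ref{lem:R}, the two coverings for $l=0$ become homeomorphic after adding copies of $S^2\times S^2$. Their Euler characteristics agree, so the same number of copies is added on both sides. Hence $Y$ and $Y'$ are homeomorphic once $l$ is large enough. Their fundamental groups are non-trivial free products, so they have trivial centre. This proves~\eqref{F2}.

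Finally, put $\gamma_d=\cos(\pi d/8)$. Then $\gamma_9=\gamma_{25}=-\gamma_1$ and $\gamma_5=-\gamma_3$, so
\[ \gamma(Y)=\bigl(-\gamma_1^{17}\gamma_3^{12}\bigr)^{403}\qquad\text{and}\qquad
   \gamma(Y')=\bigl(\gamma_1^{17}\gamma_3^{12}\bigr)^{403}\;.\qedhere \]
\end{proof}

\begin{Corollary}\label{cor:all}
Let $n\ge4$ and $T=T^{n-4}$. The manifolds $Y\times T$ and $Y'\times T$ are homeomorphic but not diffeomorphic. With the metrics pulled back from any metric on $B\times T$, they are isospectral on $p$-forms for every~$p$.
\end{Corollary}

\begin{proof}
The last statement is Sunada's argument~\cite{Su}. The Hodge Laplacian of a finite covering is that of the base, twisted by the flat bundle of the permutation representation. The two flat bundles are isomorphic by Theorem~\ref{thm:four}~\eqref{F1}. The manifolds are homeomorphic by Theorem~\ref{thm:four}~\eqref{F2}.

Suppose that $f\colon Y\times T\to Y'\times T$ is a diffeomorphism, and let $\rho$ and $\rho'$ be the projections to~$T$. On fundamental groups, $f$ preserves the centre~$\pi_1(T)$. Therefore $\rho'\circ f$ is homotopic to a map $(y,\tau)\mapsto A\tau+\psi(y)$, with $A\in\mathrm{GL}_{n-4}(\Z)$ and $\psi\colon Y\to T$ smooth. After composing $f$ with a diffeomorphism of $Y\times T$, we may assume that $\rho'\circ f$ is homotopic to~$\rho$.

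A regular preimage of a point under a smooth homotopy is a normally framed bordism in $Y\times T\times[0,1]$. It joins a fibre $Y$ of $\rho$ to a fibre of $\rho'\circ f$, which is diffeomorphic to~$Y'$. So every $\Pin^+$-structure on $Y\times T$ induces bordant structures on $Y$ and~$Y'$. The group $H^1(Y\times T;\Z/2)$ maps onto the first cohomology of each fibre, so all structures on that fibre are induced equally often. Averaging gives $\gamma(Y)=\gamma(Y')$, which contradicts Theorem~\ref{thm:four}~\eqref{F3}.
\end{proof}

\end{document}
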